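# Random walk on random planar maps in the carpet phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Boltzmann planar maps with large faces are coded by labelled looptrees and depend on an index $\alpha\in(1,2)$. For $\alpha\in(3/2,2)$ their scaling limit is a random Sierpiński carpet. We study simple random walk on the maps in this range. We prove that the effective resistance grows polynomially, with an exponent $\zeta\in(0,1/2]$ depending only on $\alpha$. Consequently the spectral dimension exists, equals $2\alpha/(\alpha+\zeta)$ and is strictly less than two. We also prove that the rescaled resistance metrics are tight and do not degenerate, so that along subsequences the random walk converges to a diffusion on the stable carpet.

## 1. Introduction

Random planar maps are the discrete surfaces of two-dimensional quantum gravity [1]. A basic observable of such a surface is its *spectral dimension*
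$$d_{\mathrm s}=-2\lim_{n\to\infty}\frac{\log p_{2n}(o,o)}{\log n},$$
where $p_n$ is the transition probability of simple random walk and $o$ is the root. For strongly recurrent graphs it is governed by the growth of volume and effective resistance [22], and the resistance is usually the harder of the two.

On tree-like graphs the resistance is controlled by small separating sets. In this way Björnberg and Stefánsson [7] found the value $2\alpha/(\alpha+1)$ for infinite looptrees of index $\alpha$. Archer constructed Brownian motion on stable looptrees and treated general decorated trees [2]. At the other extreme, the uniform infinite planar triangulation has subpolynomial resistance growth, spectral dimension $2$ and displacement exponent $1/4$, by work of Gwynne and Miller [19] and Gwynne and Hutchcroft [18].

The maps with large faces of Le Gall and Miermont [24] lie between these cases. They arise as gaskets of critical $O(n)$ models on random maps. Curien, Miermont and Riera [16] proved that they have a scaling limit, a quotient of the stable looptree which is homeomorphic to the Sierpiński carpet when $\alpha\ge3/2$. Less is known about random walk on them. The infinite map is recurrent [6], and Lee's results on unimodular planar graphs bound its spectral dimension by $2$ [23]. Curien and Marzouk [15] bounded the displacement exponent by $1/3$ and asked for its true value. For $\alpha<3/2$ they also obtained a polynomial lower bound on the resistance from cut edges.

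A carpet cannot be disconnected by removing finitely many points. The recent constructions of diffusions on non-simple conformal loop ensemble gaskets and on critical planar percolation clusters [17, 26] concern spaces which can be disconnected in this way. The theory of Barlow and Bass [3] for the deterministic carpet relies on reflection symmetries of the space itself, which a random carpet does not have.

### 1.1. Main results

Give a rooted bipartite planar map the weight $\prod_f q_{\deg(f)/2}$, the product being over its faces. We assume that $\mathbf q=(q_k)$ is admissible and critical, and that
$$q_k\sim \mathrm{const}\cdot c_{\mathbf q}^{-k}\,k^{-\alpha-1/2},\qquad \alpha\in(3/2,2),\tag{1.1}$$
where $c_{\mathbf q}$ is the growth constant in (2.1) below. This is Assumption (A) of [24] for these values of $\alpha$. Let $M_\infty$ be the local limit of large Boltzmann maps [6]. Write $d$ for graph distance, $R$ for effective resistance, $B(x,r)$ for closed graph balls, and $\tau_r$ for the exit time from $B(o,r)$ of simple random walk started at $o$.

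**Theorem 1.1.** *There is a number $\zeta\in(0,1/2]$, depending only on $\alpha$, such that almost surely in $M_\infty$*
$$R(o,B(o,r)^c)=r^{2\zeta+o(1)},\qquad \tau_r=r^{2\alpha+2\zeta+o(1)},$$
*and the spectral dimension exists and satisfies*
$$d_{\mathrm s}=\frac{2\alpha}{\alpha+\zeta}\in\Big[\frac{4\alpha}{2\alpha+1},\,2\Big).$$

Thus the resistance across a face of degree $s$ is about $s^{\zeta}$. The looptree formula of [7] is the same formula with $\zeta=1$.

Next let $M_n$ be a Boltzmann map conditioned to have at least $n$ and fewer than $2n$ vertices. Let $\mu_n$ give mass $1/n$ to each vertex. Let $X^n$ be the walk on $M_n$ which starts at a uniform vertex and crosses each incident edge at rate one.

**Theorem 1.2.** *There are constants $\varrho_n=n^{\zeta/\alpha+o(1)}$ such that every sequence $n\to\infty$ has a subsequence along which*
$$(M_n,\ n^{-1/(2\alpha)}d,\ \varrho_n^{-1}R,\ \mu_n)\longrightarrow(\mathcal S,D,R_{\mathcal S},\mu)$$
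*in law, in the Gromov–Hausdorff–Prokhorov sense jointly for the two metrics. Here $(\mathcal S,D,\mu)$ is a rescaled $\alpha$-stable carpet. Almost surely $R_{\mathcal S}$ is a resistance metric on $\mathcal S$, and*
$$R_{\mathcal S}(x,y)=D(x,y)^{2\zeta+o(1)}\quad\text{uniformly as }D(x,y)\to0.$$
*Along the same subsequence, $(X^n_{n\varrho_nt})_{t\geq0}$ converges to the diffusion associated with $(R_{\mathcal S},\mu)$.*

We do not determine the value of $\zeta$ or prove that $R_{\mathcal S}$ is independent of the subsequence. The argument does not cover the endpoint $\alpha=3/2$.

The proof has two main steps.

1. We explore the map along Poisson families of random walk excursions, on the map and on its dual. This turns resistance bounds holding with positive probability into bounds holding with high probability, much as the van den Berg–Kesten inequality does in percolation. Peeling along a random walk was introduced by Benjamini and Curien [5].
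2. We show that the resistance must grow. Otherwise two crossing currents would give a map of finite energy onto a square, sending faces of positive capacity to points. This contradicts Lebesgue's differentiation theorem. The idea is related to Hino's blow-up arguments for martingale dimension [20].

### 1.2. Outline and notation

Section 2 describes the model and gives basic estimates. In Section 3 we state the volume and resistance bounds, deduce the two theorems, and then prove the bounds. The Appendix contains the auxiliary proofs concerning excursions and labelled trees.

We put $\beta=\alpha-1/2$, so that $\beta>1$. The number of vertices of a set or map $A$ is $|A|$. The energy of an antisymmetric function $\theta$ on oriented edges is $\mathcal E(\theta)=\sum_e\theta(e)^2$, each edge counted once. For a function $\phi$ on vertices, $\mathcal E(\phi)=\mathcal E(d\phi)$. Thus $R(A,B)^{-1}$ is the least energy of a function equal to $1$ on $A$ and $0$ on $B$. The energy of a maximum or minimum of functions is at most the sum of their energies. Resistance within a subgraph $G$ is written $R_G$. Positive constants $c,C$ may change from line to line, and $f\asymp g$ means $cg\le f\le Cg$.

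## 2. Boltzmann maps and labelled trees

Let $W_L$ be the total weight of maps whose root face, called the *outer face* and given weight one, has degree $2L$. Let $W_L^\bullet$ be the corresponding sum over maps with a marked vertex $y$. The associated probability laws are $P_L$ and $P_L^\bullet$. We call $L$ the half-perimeter. The boundary consists of $2L$ *sides* and $2L$ *corners* $x_0,\dots,x_{2L-1}$, with indices taken modulo $2L$ and increasing to the right. Both laws are invariant under rotating the root and under reflection.

We write $P$ and $P^\bullet$ for the Boltzmann laws of rooted and of rooted marked maps, and $P^{(n)}$ and $P_\infty$ for the laws of $M_n$ and $M_\infty$. The law $P^\bullet$ is a mixture of the $P_L^\bullet$ with weights $\asymp L^{-\alpha-1}$. Conditioned on $n\le|M|<2n$, the laws of the map under $P$ and $P^\bullet$ are within a factor two of each other.

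### 2.1. Peeling

The following facts are in [9, 10, 13]. We have
$$W_L\asymp c_{\mathbf q}^L(L+1)^{-\beta-1},\qquad W_L^\bullet=c_{\mathbf q}^Lh(L),\qquad h(L)=4^{-L}\binom{2L}{L}.\tag{2.1}$$
In particular the mean of $|M|$ under $P_L$ is of order $(L+1)^\alpha$.

To *peel* a boundary side is to delete its edge. Either an inner face merges with the outer face, or the edge is a bridge and the map splits into two *pieces*. A piece of half-perimeter zero is a single vertex. A *contact corner* of a piece is a corner at which a deleted edge was attached.

Suppose the sides to be peeled are chosen using only the revealed information and independent randomness. Then at any stopping time the unrevealed pieces are conditionally independent. Their laws are $P_\ell$, or $P^\bullet_\ell$ for the piece containing $y$, where $\ell$ is the half-perimeter of the piece.

In a marked map we peel only the *main piece*, which contains $y$, and reveal the other pieces as they are cut off. Its half-perimeter $L_i$ moves from $L$ to $L+k\geq0$ with probability
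$$\nu(k)\,h(L+k)/h(L).\tag{2.2}$$
Here $\nu$ is a centred law with $\nu(\pm k)\asymp k^{-\beta-1}$ for large $k$, positive on all negative integers. When $k<0$, a piece of half-perimeter $-k-1$ is cut off, on the left or the right with equal probability. Under $P_L$, following a specified piece, the same formula holds with $h(L)$ replaced by $c_{\mathbf q}^{-L}W_L$.

In the marked case $L_i$ is a martingale. On the information revealed by $i$ steps, $P_\infty$ has density $L_i/E^\bullet L_0$ with respect to $P^\bullet$.

**Lemma 2.1.** *Let $1\le\sigma\le L/2$. For any peeling, with $P_L^\bullet$-probability at least $1-Cm\sigma^{-\beta}$, we have $|L_i-L|<\sigma$ for all $i\le m$, and the pieces cut off in these steps have fewer than $\sigma^\alpha$ vertices in total.*

*Proof.* By truncation and Kolmogorov's inequality, a $\nu$-walk deviates by $\sigma$ within $m$ steps with probability at most $Cm\sigma^{-\beta}$. By (2.2), the density of our process with respect to this walk is bounded at the first deviation, unless the process jumps below $L/4$. Such a jump has probability at most $CL^{-\beta}$ per step. Before the deviation, the mean volume cut off per step is at most $C\sum_{\ell\le2\sigma}\ell^{\alpha-\beta-1}\le C\sigma^{1/2}$. Apply Markov's inequality. ∎

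To *peel inside an arc* of length $\sigma\le L$, we peel its middle side, replace the arc by its remaining sides together with the new ones, and repeat until the half-perimeter has changed by at least $\sigma/10$. Before the last step, no side outside the arc is removed and the arc has length at most $6\sigma/5$. By Lemma 2.1, at least $c\sigma^\beta$ steps are performed with probability at least $c$. Comparing transition probabilities gives the same statement under $P_L$.

Let $\mathbf D_s$ be the mixture of the laws $P_\ell$ with $\ell$ a uniform integer in $[2s/3,5s/6]$. For $a\in(0,1/20)$ put $b=\lceil as\rceil$, and consider in such a map the two arcs
$$J=[x_{-b},x_0],\qquad I=[x_s,x_{s+b}].\tag{2.3}$$

**Lemma 2.2.** *Let $s$ be large, $L\ge s$, and $\mathcal A$ a set of maps. Under $P_L$ or $P^\bullet_L$, with probability at least $c_a\mathbf D_s(\mathcal A)$, peeling can produce a piece $H\in\mathcal A$, of half-perimeter $\ell\in[2s/3,5s/6]$, whose first $2\ell-b$ boundary sides are those of the original map.*

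*Proof.* Peel inside the arc formed by the $b$ sides preceding $x_0$. The expected number of steps is at least $cb^\beta$. At each step, and for each $\ell$ in the stated range, there is probability at least $cs^{-\beta-1}$ of ending the procedure by cutting off a piece of half-perimeter $\ell$ on the right. Rooted at $x_0$, this piece has law $P_\ell$ and the required boundary. Sum over these disjoint events. ∎

### 2.2. Bounds from the labelled trees

We recall the coding of [8], in the form used in [24]. A *mobile* is a two-type tree whose white vertices carry labels $Z$. White vertices correspond to the vertices of the map other than $y$, and black vertices to faces. The label $Z(v)$ equals $d(v,y)$ up to an additive constant. Labels decrease by at most one between consecutive white corners in contour order. Each white corner is joined to the next one with a smaller label, or to $y$ if there is none. Consequently
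$$d(u,v)\le Z(u)+Z(v)-2\min_{[u,v]}Z+2,\tag{2.4}$$
where $[u,v]$ is a contour interval.

Under $P^\bullet$ the map is coded by a sign and one nontrivial Galton–Watson mobile. Under $P_L^\bullet$ the boundary labels form a uniform $\pm1$ bridge, and an independent mobile is rooted at the upper end of each down-step. We use the following facts from [24, Sections 3–6].

- A white vertex has a geometric number of children. A black vertex has $k$ children with probability $\asymp k^{-\alpha-1}$ for large $k$. The label increments around different black vertices are independent random walk bridges of finite step variance.
- A mobile has at least $m$ white vertices with probability asymptotic to $cm^{-1/\alpha}$.
- In an infinite forest of mobiles, speed up time by $m$, divide labels by $m^{1/(2\alpha)}$, and divide the index of the current tree by $m^{1/\alpha}$. These processes converge to continuous processes. This holds in depth-first order and in contour order, and the two clocks are asymptotically proportional.

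The next three lemmas are proved in the Appendix.

**Lemma 2.3.** *Fix $\delta>0$. For all large $r$, each of the following holds with $P_L^\bullet$-probability at least $1-\delta$.*

1. *$d(x_0,x_j)\le C\sqrt j$ for a given $j$, and $\max_id(x_i,y)\le C\sqrt L$. Here $C=C(\delta)$.*
2. *If $L\ge r^2$, every vertex $u$ within distance $2r$ of a given arc of length $r^2$ has $|B(u,r/2)|\ge v_0r^{2\alpha}$. Here $v_0=v_0(\delta)>0$.*
3. *If a given set $\mathcal C$ of corners cannot be covered by $N(\delta,V)$ arcs of length $r^2$, at least $Vr^{2\alpha}$ vertices lie within distance $r$ of $\mathcal C$.*
4. *If $L\ge r^2/N$ and a given nonempty set $\mathcal C$ is covered by $N$ arcs of length $r^2$, some inner face has vertices $u_1,u_2$ with*
$$d(\mathcal C,u_1)\le r,\qquad d(\mathcal C,u_1)+d(u_2,y)\le d(\mathcal C,y)-\eta r.$$
*Here $\eta=\eta(\delta,N)\in(0,1)$.*

**Lemma 2.4.** *Let $r\ge1$ and $K=n^{1/(2\alpha)}/r\ge2$. For each $A$, a uniform vertex $y$ of $M_n$ satisfies $\sum_v(d(y,v)+r)^{-2\alpha}\le C_A\log K$ with probability at least $1-C_AK^{-A}$.*

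**Lemma 2.5.**

1. *For any set $\mathcal A$ of maps, $P_L(\mathcal A)\le CP_L^\bullet(\mathcal A)^{1/2}$ and $P_L^\bullet(\mathcal A)\le CP_L(\mathcal A)^{1/3}$.*
2. *$P^\bullet(d(o,y)\ge r)\le Cr^{-2}$.*
3. *The $P^\bullet$-probability of having at most $n$ vertices and more than $Cn$ edges is at most $Ce^{-cn}$. Also $P^{(n)}(\max_v\deg v\ge k)\le Cn^2e^{-ck}$ for $k\le n$.*
4. *For each $\delta>0$ there is $C$ such that, if $\mathcal A$ does not depend on the root, then $\mathbf D_s(\mathcal A)\le\delta+C\sum_nP^{(n)}(\mathcal A)$ for large $s$. The sum is over powers of two in $[s^\alpha/C,Cs^\alpha]$.*

The boundary labels rescale to a Brownian bridge, and label differences bound distances from below. By Lemma 2.5(1) we can therefore fix $a_0\in(0,1/20)$ and $c_0\in(0,1)$ such that, for $a=a_0$ and large $s$,
$$\mathbf D_s(d(I,J)\ge c_0\sqrt s)\ge0.99.\tag{2.5}$$

### 2.3. A bound on resistances along the boundary

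We use two resistance scales, which will turn out to be comparable. Let $\kappa_a(s)$ be a number with
$$\mathbf D_s(R(I,J)\le\kappa_a(s))\ge0.9,\qquad\mathbf D_s(R(I,J)\ge\kappa_a(s))\ge0.1,$$
and put $\kappa=\kappa_{a_0}$. By (2.5), $\kappa(s)>0$ for large $s$. Put $\delta_1=c_{a_0}/2$, with $c_{a_0}\le1$ from Lemma 2.2, and define
$$\varrho(s)=\inf\{t\ge1:\ P_L(R(x_0,x_j)\le t)\ge\delta_1\text{ for all }L\text{ and }0\le j\le s\}.$$
This function is nondecreasing. Since $R\le d$, Lemmas 2.3(1) and 2.5(1) give $\varrho(s)\le C\sqrt s$.

For a vertex set $Q$ in a finite graph, the *excursions from $Q$ at rate $t$* are defined as follows. Along each oriented edge starting in $Q$, launch an independent Poisson($t$) number of random walks, each stopped on returning to $Q$. The mean number which hit a disjoint set $Q'$ is $t/R(Q,Q')$. By Lemma 4.1, for any antisymmetric $\theta$,
$$\mathbb P\Big(\Big|\sum\theta\Big|\ge u\text{ along an initial segment of some excursion}\Big)\le Ct\,\mathcal E(\theta)/u^2.\tag{2.6}$$

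**Lemma 2.6.** *Let $(\Delta,g(s))$ be $(d,\sqrt s)$ or $(R,\varrho(s))$. Under $P_L$ and $P_L^\bullet$, for $j\le s$,*
$$\mathbb P(\Delta(x_0,x_j)>\lambda g(s))\le C\exp(-c\lambda^{1/3}).$$

*Proof.* By Lemma 2.5(1) it suffices to treat $P_L$. Consider $R$, and put $t=1+\varrho(s)$. Start with $Q_0=\{x_0\}$. Obtain $Q_{i+1}$ by adding the vertices visited by the excursions from $Q_i$ at rate $t$. Whenever a vertex is visited, peel all its edges. This is a legitimate exploration, because a newly visited vertex lies on the boundary of a piece.

Suppose that $x_j\notin Q_i$. Follow the original boundary from $x_j$ back towards $x_0$ until the first deleted edge. This traces an arc of length at most $s$ on the boundary of an unrevealed piece, and it ends within distance one of $Q_i$. Hence $R(Q_i,x_j)\le t$ with conditional probability at least $\delta_1$. It follows that $\mathbb P(x_j\notin Q_k)\le e^{-ck}$.

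Let $\phi$ be the potential equal to $0$ at $x_0$ and $1$ at $x_j$. If $x_j\in Q_k$, then $\phi$ increases by at least $1/k$ along some excursion. Given the map, (2.6) bounds the probability of this by $Ck^3t/R(x_0,x_j)$. Therefore $P_L(R(x_0,x_j)>2Ck^3t)\le2e^{-ck}$.

For $d$, take $Q_{i+1}$ to be the $C\sqrt s$-neighbourhood of $Q_i$ and use Lemma 2.3(1). ∎

The triangle inequality now gives
$$\varrho(2s)\le C\varrho(s).\tag{2.7}$$
Call $(\Delta,g)$ *regular* if $g(s')\le C(s'/s)^\xi g(s)$ for some $\xi>0$ and all $1\le s'\le s$. In that case, dyadic chaining and Lemma 2.6 show that under either law, for every $k$,
$$\mathbb E\big[(\operatorname{diam}_\Delta[x_0,x_s])^k\big]\le C_kg(s)^k.\tag{2.8}$$
The pair $(d,\sqrt s)$ is regular. Regularity of $(R,\varrho)$ is proved in Section 3.4.

## 3. Random walk and spectral dimension

In statements about $M_n$ we write $K=n^{1/(2\alpha)}/r$, and assume $r\ge1$ and $K\ge2$. An event is called *likely* if, for every $A$, its probability is at least $1-C_AK^{-A}$, uniformly in $n$ and $r$. Constants in the definition of the event may depend on $A$.

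**Theorem 3.1.** *The pair $(R,\varrho)$ is regular. For each $\varepsilon>0$ and $r\ge K^\varepsilon$, it is likely that every $x\in M_n$ satisfies*
$$K^{-\varepsilon}r^{2\alpha}\le|B(x,r)|\le K^\varepsilon r^{2\alpha},\tag{3.1}$$
$$R(B(x,r),B(x,2r)^c)\ge K^{-\varepsilon}\varrho(r^2),\tag{3.2}$$
$$R_{B(x,K^\varepsilon r)}(x,v)\le K^\varepsilon\varrho(r^2)\quad\text{for all }v\in B(x,r).\tag{3.3}$$

### 3.1. Proofs of the main results

We first obtain the exponent by comparing a map with a coarse network, in the spirit of [3, 21].

**Lemma 3.2.** *There is $\zeta=\zeta(\alpha)\in(0,1/2]$ such that, for every $\varepsilon>0$ and all $s,t\ge1$,*
$$c_\varepsilon t^{\zeta-\varepsilon}\le\varrho(ts)/\varrho(s)\le C_\varepsilon t^{\zeta+\varepsilon}.$$

*Proof.* Fix a small $\varepsilon$ and a large $K$, and let $n\to\infty$. We work on the events of Theorem 3.1 at the finitely many radii used below.

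Let $\Gamma$ be a graph on an $r/2$-separated, $2r$-dense subset of $M_n$. Suppose it joins all pairs at distance at most $10r$ and no pair at distance more than $20r$. We claim that
$$1+\operatorname{diam}(\Gamma,R_\Gamma)=K^{O(\varepsilon)}\big(1+\operatorname{diam}(M_n,R)/\varrho(r^2)\big).\tag{3.4}$$

By (3.1), the balls of radius $CK^\varepsilon r$ around the points of $\Gamma$ have overlap at most $K^{C\varepsilon}$. Thus (3.3) gives $\mathcal E_\Gamma(f)\le K^{C\varepsilon}\varrho(r^2)\mathcal E(f)$ for every $f$ on $M_n$. Hence $R\le K^{C\varepsilon}\varrho(r^2)R_\Gamma$ on $\Gamma$. The remaining vertices of $M_n$ are handled by (3.3).

Conversely, (3.2) provides for each $u\in\Gamma$ a function $\phi_u$ with values in $[0,1]$, equal to $1$ on $B(u,2r)$ and $0$ outside $B(u,4r)$, of energy at most $K^{C\varepsilon}/\varrho(r^2)$. Given $F$ on $\Gamma$, put $f=\sum_uF(u)\phi_u/\sum_u\phi_u$. The points $u$ contributing at the ends of any one edge are mutually adjacent in $\Gamma$. Therefore
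$$\mathcal E(f)\le K^{C\varepsilon}\mathcal E_\Gamma(F)/\varrho(r^2),\qquad|f(u)-F(u)|^2\le\mathcal E_\Gamma(F).$$
This gives $\sqrt{R_\Gamma}\le2+\sqrt{K^{C\varepsilon}R/\varrho(r^2)}$ and proves (3.4).

Put $p=n^{1/\alpha}$ and apply Theorem 3.1 at radius $r_0=K^{-\varepsilon}\sqrt p$. The map is covered by $K^{C\varepsilon}$ balls of radius $r_0$, and it is not contained in a ball of radius $2r_0$. Its resistance diameter is therefore $K^{O(\varepsilon)}\varrho(p)$. So (3.4) equals $K^{O(\varepsilon)}\varrho(p)/\varrho(p/K^2)$.

Now take a second weight sequence with the same $\alpha$, possibly the same sequence, and any $n'\to\infty$. By [16, Theorem 1.1], maps with exactly $m$ vertices, with distances divided by $(\mathfrak s_{\mathbf q}m)^{1/(2\alpha)}$ for a suitable constant $\mathfrak s_{\mathbf q}$, converge to the stable carpet. The limit depends only on $\alpha$. So does the limit law of $|M_n|/n$, by the tail asymptotics for the size of a mobile.

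We can thus couple the two rescaled maps so that their Gromov–Hausdorff distance tends to zero. Take a maximal $r$-separated set in the first map and join points at distance at most $15r$. This graph is an admissible $\Gamma$ for both maps. Hence, for all large $p$ and $p'$,
$$\frac{\varrho(p)}{\varrho(p/K^2)}\le K^{C\varepsilon}\frac{\varrho'(p')}{\varrho'(p'/K^2)}.$$
Multiplying over successive scales and letting $\varepsilon\to0$ shows that $\log\varrho(s)/\log s$ has a limit $\zeta$, the same for both sequences. It also gives the stated uniform bounds. Regularity gives $\zeta>0$, and $\varrho(s)\le C\sqrt s$ gives $\zeta\le1/2$. ∎

*Proof of Theorem 1.1.* Fix $\varepsilon>0$. Let $\mathcal A_r$ be the event that at most $m=r^{10}$ edges meet $B(o,r^2)$ and that
$$r^{2\alpha-\varepsilon}\le\sum_{v\in B(o,r)}\deg v\le r^{2\alpha+\varepsilon},\qquad R(o,B(o,r)^c)\ge r^{2\zeta-\varepsilon},\qquad\max_{v\in B(o,r)}R_{B(o,r^2)}(o,v)\le r^{2\zeta+\varepsilon}.$$
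This event is determined by the first $m$ steps of the peeling which deletes edges in order of distance from $o$.

Under $P_\infty$, both $L_0$ and each increment of $L_i$ exceed $k$ with probability at most $Ck^{1/2-\beta}\le Ck^{-1/2}$. Hence $P_\infty(L_m>2r^{32})\le C/r$, and
$$P_\infty(\mathcal A_r^c)\le C/r+Cr^{32}P^\bullet(\mathcal A_r^c,\ M\text{ has at least }m\text{ edges}).$$
Maps with more than $r^{70}$ vertices contribute at most $Cr^{-35}$ to the last probability. By Lemma 2.5(3), maps with fewer than $cm$ vertices contribute an exponentially small amount. For the remaining sizes, $K$ lies between two positive powers of $r$ at both radii $r$ and $r^2$. Theorem 3.1, Lemma 3.2 and the degree bound make their contribution smaller than any power of $r$.

Thus $P_\infty(\mathcal A_r^c)\le C/r$. Apply Borel–Cantelli along dyadic $r$, and then monotonicity. Almost surely the degree sum of $B(o,r)$ is $r^{2\alpha+o(1)}$, and both $R(o,B(o,r)^c)$ and $\max_{v\in B(o,r)}R(o,v)$ are $r^{2\zeta+o(1)}$.

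The rest is standard; cf. [22]. The resolvent satisfies
$$G(\lambda):=\sum_{k\ge0}\frac{p_k(o,o)}{(1+\lambda)^{k+1}\deg o}=\sup_f\frac{f(o)^2}{\mathcal E(f)+\lambda\sum_vf(v)^2\deg v}.$$
Take $\lambda=r^{-2\alpha-2\zeta}$. Testing with the potential between $o$ and $B(o,r)^c$ gives $G(\lambda)\ge r^{2\zeta-o(1)}$. Averaging $f(o)^2\le2f(v)^2+2R(o,v)\mathcal E(f)$ over the ball gives the matching upper bound. So $G(1/N)=N^{\vartheta+o(1)}$, with $\vartheta=\zeta/(\alpha+\zeta)>0$.

Since $p_{2k}(o,o)$ is nonincreasing and odd returns are impossible,
$$cn\,p_{2n}(o,o)\le G(1/n),\qquad G(1/N)\le CG(1/n)+Np_{2n}(o,o).$$
Taking $N=n^{1+\varepsilon}$ yields $p_{2n}(o,o)=n^{\vartheta-1+o(1)}$. This is the claimed spectral dimension.

Given the map, $\mathbb E\tau_r\le r^{2\alpha+2\zeta+o(1)}$ by the commute time identity. The number of visits to $o$ before $\tau_r$ is geometric with mean $r^{2\zeta+o(1)}$, whereas the mean number by time $n$ is $n^{\vartheta+o(1)}$. By Markov's inequality, $\tau_r$ lies outside $[r^{2\alpha+2\zeta-\varepsilon},r^{2\alpha+2\zeta+\varepsilon}]$ with polynomially small probability. Apply Borel–Cantelli again. ∎

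*Proof of Theorem 1.2.* Put $\varrho_n=\varrho(n^{1/\alpha})$. By Theorem 3.1 and Lemma 3.2, with probability at least $1-C_\varepsilon/K_0$, for all dyadic $K\in[K_0,n^{1/(4\alpha)}]$,
$$d(x,v)\le r\ \Rightarrow\ R(x,v)\le K^{-2\zeta+\varepsilon}\varrho_n,\qquad d(x,v)>2r\ \Rightarrow\ R(x,v)\ge K^{-2\zeta-\varepsilon}\varrho_n.$$
The first implication, together with [16] and the Arzelà–Ascoli theorem, gives subsequential limits. Both implications pass to the limit. They prove the stated asymptotics and show that $R_{\mathcal S}$ is a metric inducing the topology of $\mathcal S$. By (3.1), $\mu$ has full support.

Approximate finitely many distinct points of $\mathcal S$ by vertices of $M_n$, and reduce the rescaled network to these vertices. Each reduced conductance is at most the reciprocal of the corresponding resistance, so the conductances converge along a subsequence. The limiting network is connected, since the resistances stay bounded. Thus $R_{\mathcal S}$ is a resistance metric.

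Croydon's theorem [12] states that pointed Gromov–Hausdorff–Prokhorov convergence of compact resistance metric spaces, with finite measures of full support, implies convergence of the associated processes. It applies here. The limit has continuous paths because the rescaled jumps have size at most $1/\varrho_n$. ∎

It remains to prove Theorem 3.1.

### 3.2. Bounds on the volume

**Lemma 3.3.** *Let $(\Delta,g)$ be one of the pairs in Lemma 2.6, and suppose it is regular. For each $\varepsilon>0$, it is likely that every $\Delta$-ball of radius $K^\varepsilon g(r^2)$ in $M_n$ has at least $cr^{2\alpha}$ vertices.*

*Proof.* Fix $s$ and explore a marked map in rounds. A round starts from a corner of the main piece, initially $x_0$. If the half-perimeter is $L$, we peel inside the arc of length $\sigma=\min(L,s)$ starting at that corner. The next round starts from an endpoint, in the main piece, of the last deleted edge. The *cost* of a round is the $\Delta$-distance between these two starting points.

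After the last step, one half of the arc is intact on the boundary of one of the new pieces. It connects an end of the initial arc to the last deleted edge. Applying (2.8) to both arcs shows that the conditional $k$th moment of the cost is at most $C_kg(\sigma)^k$.

A round has *level* $j$ if it starts with $L<s$ and $2^j\le L<2^{j+1}$. Each of its steps has probability at least $cL^{-\beta}$ of reducing the half-perimeter to at most $L/4$. The round therefore ends in this way with probability at least $c$. By the martingale property, level $j$ is then never revisited with probability at least $1/2$. So the number of rounds at each level has a uniform geometric tail.

First take $s=\infty$ and work under $P_L^\bullet$. The exploration ends at $y$, and $\max_iL_i/L$ is tight. Summing over levels and using regularity shows that $\Delta(x_0,y)/g(L)$ is tight. By Lemma 2.5(1), there are therefore $c_1,C_1$ such that, with $P_L$-probability at least $1/2$, at least $c_1L^\alpha$ vertices lie within $\Delta$-distance $C_1g(L)$ of $x_0$. Call a piece with this property *good*, rooting it where it was attached.

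Now take $s$ large and finite, and work under $P^\bullet$. A round starting with $L\ge s$ has probability at least $c$ of ending by cutting off a good piece with half-perimeter in $[s/4,s/2]$. Stop when this happens or when the main piece is reduced to $y$. The number of these rounds also has a geometric tail.

Half-perimeter $2^j$ is reached with probability at most $C2^{-j}$. For $k>1/\xi$, Minkowski's inequality therefore bounds the $L^k$ norm of the total cost by
$$C_k\sum_{2^j\le2s}2^{-j/k}g(2^j)\le C_ks^{-1/k}g(s).$$
A ball containing less than half of the map misses $y$ with conditional probability at least $1/2$. Also $P^\bullet(n\le|M|<2n)\asymp1/p$, where $p=n^{1/\alpha}$. For $s\le p$ and $\lambda\ge1$ we obtain
$$P^{(n)}\big(|B_\Delta(o,\lambda g(s))|<cs^\alpha\big)\le C_k(p/s)\lambda^{-k}.\tag{3.5}$$
For bounded $s$ this is trivial after decreasing $c$.

Put $s_j=2^{-j}r^2$ and $\lambda_j=(p/s_j)^\eta$, where $\eta<\min(\xi,\varepsilon)/4$. Call $x$ *deficient at scale $j$* if $|B_\Delta(x,\lambda_jg(s_j))|<cs_j^\alpha$. By (3.5), Lemma 2.5(3) and Markov's inequality, it is likely that for every $j$ fewer than $cs_{j+1}^\alpha$ vertices are deficient at scale $j$.

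No vertex is deficient at the smallest scale. The ball of a vertex which is not deficient at scale $j+1$ contains a vertex which is not deficient at scale $j$. Chaining proves the lemma, since $\sum_j\lambda_jg(s_j)\le CK^{2\eta}g(r^2)$. ∎

For $\Delta=d$, applied at a slightly smaller radius, this gives the lower bound in (3.1). In particular, it is likely that all balls of radius $r/4$ have at least $nK^{-5}$ vertices. The sum in Lemma 2.4 changes by a bounded factor when its centre moves by $r$. Hence it is likely that
$$\sum_v(d(x,v)+r)^{-2\alpha}\le C\log K\quad\text{for every }x\in M_n.\tag{3.6}$$
This gives the upper bound in (3.1).

### 3.3. Bounds on the resistance

The next proposition converts the crossing resistance $\kappa_a$ into a lower bound holding with high probability. The inequality $\beta>1$ is essential here.

**Proposition 3.4.** *Given $a$ and $\delta>0$ there is $\Lambda_0$, and given also $\Lambda_1$ there is $\lambda$, with the following property. Let $s$ be large, $\Lambda_0\le r^2/s\le\Lambda_1$ and $L\ge r^2$. If $\mathcal C$ is a set of corners contained in an arc of length $r^2$, then*
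$$P_L^\bullet\Big(R\big(\mathcal C,\{v:d(v,\mathcal C)\ge2r\}\big)\ge\kappa_a(s)/\lambda\Big)\ge1-\delta.$$

*Proof.* Write $\Lambda=r^2/s$, $b=\lceil as\rceil$ and $T=\kappa_a(s)$. We may assume $T>0$. Take $v_0=v_0(\delta/2)$ from Lemma 2.3(2). For an arc $I_0$ of length $b$, put
$$F=\{u:\ d(u,I_0)\ge r,\ |B(u,r/2)|\ge v_0r^{2\alpha}\}.$$
We shall prove that, as $\Lambda\to\infty$ and uniformly in $s$ and $L$,
$$P_L^\bullet(R(I_0,F)<T/\lambda)\le o(1/\Lambda)+C_a(\log\Lambda)^3/\lambda.\tag{3.7}$$

This suffices. Cover the given arc by $O(\Lambda/a)$ subarcs $I_0$. By (2.8), each has diameter at most $r$ with probability $1-o(1/\Lambda)$. On the event of Lemma 2.3(2), $F$ contains all vertices at distance $\lceil r\rceil$ from $I_0$. The potential equal to $1$ on $I_0$ and $0$ on $F$ then vanishes beyond this distance. Take the maximum of these potentials over the subarcs meeting $\mathcal C$, and choose first $\Lambda_0$ and then $\lambda$.

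*Step 1: a trial.* Let $x$ be the corner at the right end of $I_0$. Suppose that $x$ lies on the current main piece $G$, whose half-perimeter is at least $L/2$. The *window* consists of the $s+2b$ sides of $G$ preceding $x$. Its middle $s$ sides are *sources*, and the $b$ sides at either end are *reflecting*. All other boundary sides are *sinks*.

Let $G^\dagger$ be the dual graph, with a vertex for each inner face and a separate leaf for each boundary side. Take the excursions at rate $1/T$ from the set of source and sink leaves, and keep those starting at sources. Follow them in random order. Whenever a walk crosses an edge still in the main piece, it does so from a boundary side of that piece, and we peel that side.

The trial stops when a sink side leaves the main piece, when $\lceil s^\beta\rceil$ peeling steps have been made, or when the excursions are exhausted. It *succeeds* if a sink side leaves because a piece is cut off to the right of the peeled side.

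*Step 2: a trial succeeds with probability at least $c_a'>0$.* Root $G$ at the left end of the source arc. By Lemma 2.2, with probability at least $c_a/10$ it contains a piece $H$ with $R_H(I,J)\ge T$. The sides of $H$ from $J$ to $I$ are sources, and those from $I$ to $J$ are sinks.

By planar duality, the conductance in $H^\dagger$ between these two sets of leaves is $R_H(I,J)$. By Rayleigh monotonicity, the conductance between sources and sinks in $G^\dagger$ is at least $T$. Some excursion then reaches a sink with probability at least $1-e^{-1}$. So with probability at least $c_a/20$ the trial stops for one of the first two reasons.

The trial is invariant in law under reflection. Hence the probability of success is half the probability of stopping for the first reason. It remains to treat the case in which $\lceil s^\beta\rceil$ steps are made with probability at least $c_a/40$.

By Lemma 2.1 there is $N=N(a)$ such that, with probability at least $c_a/80$, these steps are made and the half-perimeter changes by at most $Ns$ throughout. While this bound holds, the non-sink sides form an arc of length at most $(2N+2)s$. Each step then has probability at least $c_Ns^{-\beta}$ of cutting off on the right a piece with half-perimeter in $[(N+1)s,(N+2)s]$, which is a success. Summing over the steps proves the claim.

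*Step 3: repeated trials stay near $I_0$.* Perform trials until the first success, but at most $k=\lceil(2/c_a')\log\Lambda\rceil$ of them. Fix $\chi\in(1/\beta,1)$ and put $\sigma=\Lambda^\chi s$. Abandon the procedure if the half-perimeter deviates from $L$ by $\sigma$. By Step 2 and Lemma 2.1, except with probability
$$\Lambda^{-2}+Ck\Lambda^{-\chi\beta}=o(1/\Lambda),$$
there is a success, there is no such deviation, and fewer than $\sigma^\alpha$ vertices are cut off. We work on this event.

Before the success, the original boundary just to the right of $x$ is intact. The surviving sides of $I_0$ immediately precede $x$, so they are never sources. Consider the shortest arc ending at $x$ which contains the window and all contact corners. All peeling takes place in this arc, and its length grows by at most $C\sigma$ per trial.

The contact corners of the final main piece therefore lie in an arc of length $Ck\sigma$. The last piece cut off contains $x$ and has half-perimeter less than $2\sigma$. By (2.8), that arc and the boundary of that piece both have diameter at most $r/5$, except with probability $o(1/\Lambda)$. So every contact corner of the final main piece is within distance $2r/5+1$ of $x$.

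We now use a volume argument, as in [14]. If some $u\in F$ had been cut off, then $B(u,r/2)$ could not reach the main piece. This is impossible, because $v_0r^{2\alpha}>\sigma^\alpha$ for large $\Lambda$. Hence $F$ lies in the final main piece.

*Step 4: the flux.* The last step removes fewer than $4\sigma$ sides. Thus the successful excursion crosses to an original boundary side to the right of $I_0$. Its source was either an original side to the left of $I_0$, or a side of a face visited in an earlier trial.

Trace back in this way, and erase the immediate returns from reflecting leaves. We obtain a dual path in the original map, made of at most $k$ initial segments of excursions, joining boundary sides on the two sides of $I_0$. It crosses no edge of the final main piece.

Close this path through the outer face. Its winding number is constant on the final main piece, and we normalise it to be zero there. Along the original boundary the winding number changes only at the two ends of the path. The boundary arc not containing $I_0$ meets the main piece, since only $O(k\sigma)$ original sides were removed. The winding number is therefore $\pm1$ on $I_0$ and $0$ on $F$.

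If $\theta$ is the unit current from $I_0$ to $F$, its flux across the path is consequently $\pm1$. One of the segments carries flux at least $1/k$ in absolute value. Given the map, (2.6) bounds the probability of this by $Ck^3\mathcal E(\theta)/T=Ck^3R(I_0,F)/T$. This proves (3.7). ∎

We next pass from boundary arcs to all points of the map. A *ring* between $x$ and $y$ with radii $r<r'$ consists of a function $\phi$ with values in $[0,1]$ and a face $f$, such that:

- $d\phi$ is supported on edges within $\{r\le d(x,\cdot)\le r'\}$;
- there are connected sets $X\supseteq B(x,r)$ and $Y\supseteq B(y,r)$, both incident to $f$, with $\phi=1$ on $X$ and $\phi=0$ on $Y$.

**Proposition 3.5.** *Fix $\varepsilon\in(0,1)$ and $A$. There are $C,r_0$ such that, for $r\ge r_0$, the following holds in $M_n$ with probability at least $1-CK^{-A}$. Any $x,y$ with $d(x,y)\ge K^\varepsilon r$ have a ring with radii $r$ and $K^\varepsilon r/2$ such that*
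$$\mathcal E(\phi)\le C/\kappa(s)\quad\text{for some }s\in[r^2,K^{2\varepsilon}r^2].$$
*These rings can be chosen to use at most $K^{11}$ different faces.*

*Proof.* Work first under $P^\bullet$, peeling in order of distance from $o$. For $t\le d(o,y)$, let $H_t$ be the component of $y$ in $\{d(o,\cdot)\ge t\}$. It is the main piece at a stopping time, whose $\sigma$-field we call $\mathcal F_t$. Its contact corners $\mathcal C_t$ represent exactly its vertices at distance $t$ from $o$.

Fix $V$ and $\delta$. For a large integer $\rho$ put $u=\lfloor\eta\rho/2\rfloor$ and $s=\lfloor\eta'\rho^2\rfloor$, where $\eta,\eta'$ and $\lambda$ are chosen below. Call $t\in[\rho,3\rho)$ *useful* if some face is incident to both $B(o,t)$ and $H_{t+u}$, and
$$R_{H_t}\big(\mathcal C_t,\{v\in H_t:d(o,v)\ge t+u\}\big)\ge\kappa(s)/\lambda.\tag{3.8}$$
Call $\rho$ *bad* if all of the following hold:

- $d(o,y)\ge4\rho$;
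- $|B(o,4\rho-1)|<V\rho^{2\alpha}$;
- no $t\in[\rho,3\rho)$ is useful.

This event belongs to $\mathcal F_{4\rho}$. We claim that the constants can be chosen so that
$$P^\bullet(\rho\text{ is bad}\mid\mathcal F_\rho)\le\delta.\tag{3.9}$$

Say that $t$ is *$N$-tame* if $H_t$ has half-perimeter at least $\rho^2/N$ and $\mathcal C_t$ is covered by $N$ arcs of length $\rho^2$. Suppose $t\in[\rho,3\rho)$ is not $N$-tame. By Lemma 2.3(1) and (3), the conditional probability of the first two conditions for badness is then as small as we wish, provided $N$ is large.

Choose $N$ to make this probability at most $\delta/4$ for $t=\rho$. If $\rho$ is $N$-tame, Lemma 2.3(4) supplies $\eta$ and, with probability $1-\delta/4$, a face with vertices $u_1,u_2$. Put $g=d(\mathcal C_\rho,u_1)\le\rho$. A geodesic in $H_\rho$ from $u_2$ to $y$ stays at distance at least $\rho+g+\eta\rho$ from $o$. So some $t<3\rho$ in the grid $\rho+u\mathbb Z_{\ge0}$ has $u_1\in B(o,t)$ and $u_2\in H_{t+u}$.

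There are $O(1/\eta)$ grid points. Choose a larger $N'$ so that those which are not $N'$-tame contribute at most $\delta/4$ in total. At an $N'$-tame grid point, put $r'=\min(u/2,\rho/\sqrt{N'})$, and cover $\mathcal C_t$ by a bounded number of arcs of length $r'^2$. Apply Proposition 3.4 to each. For suitable $\eta'$ and $\lambda$, (3.8) holds at all these grid points except with probability $\delta/4$. This proves (3.9).

Use the radii $\rho_j=4^j\lceil C_1r\rceil$, $1\le j\le m$. Here $C_1\ge1$ is large enough to ensure $s\ge r^2$, and $m$ is maximal with $16\rho_m\le K^\varepsilon r$. For large $K$ we have $m\ge\frac\varepsilon2\log_4K$.

By (3.6), we can fix $V=V(\varepsilon,A)$ so that, with the required probability, every vertex of $M_n$ satisfies the volume condition at more than half of these radii. By (3.9) and Lemma 2.5(2), the $P^\bullet$-probability that at least half of the radii are bad is at most $Cr^{-2}(4\delta)^{m/2}$. After conditioning on the size, this becomes $CK^2(4\delta)^{m/2}$.

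Choose $\delta$ small and use Lemma 2.5(3) and Markov's inequality. With probability $1-CK^{-A}$, fewer than $n^2K^{-10}$ pairs of vertices have at least half of their radii bad. By the lower volume bound, any two balls of radius $r/2$ contain a pair which is not exceptional in this sense. Choose one such pair for each pair of points of a maximal $r/2$-separated set. That set has at most $2K^5$ points.

Given $x,y$ as in the statement, there is a chosen pair $x',y'$ within distance $r$ of them. It has a useful radius $t$. Extend the potential in (3.8) by $1$ outside $H_t$, and take $X=B(x',t)$ and $Y=H_{t+u}$. This is the required ring. ∎

### 3.4. Polynomial growth of the resistance

**Proposition 3.6.** *There is $\Lambda_*$ such that, for all large $p$,*
$$\kappa(p)\ge2\min\{\kappa(s):p/\Lambda_*\le s\le p\}.$$

*Proof.* Suppose not. Then along some sequence $p\to\infty$ there are $\Lambda_p\to\infty$ with $\kappa(s)\ge\kappa(p)/2$ on $[p/\Lambda_p,p]$.

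*Step 1: choosing the maps.* Under $\mathbf D_p$, let $(J_1,I_1)$ be the arcs (2.3) with $a=a_0$, and let $(J_2,I_2)$ be their rotations by $\lfloor p/6\rfloor$. The four arcs are disjoint and occur in the cyclic order $J_1,J_2,I_1,I_2$. Let $n$ be the power of two with $n\le|M|<2n$. Put $K_i=2^{3^i}$ and $r_i=n^{1/(2\alpha)}/K_i$.

By (2.5), Lemma 2.5(4) and Proposition 3.5, we can fix for each $p$ a map with the following properties:

- $n\asymp p^\alpha$;
- $R(I_j,J_j)\le\kappa(p)$ and $d(I_j,J_j)\ge c_0\sqrt p$ for $j=1,2$;
- the conclusion of Proposition 3.5 holds with $\varepsilon=1/2$ and $r=r_i$ for all $i_0\le i\le i_p$, with $\mathcal E(\phi)\le C/\kappa(p)$.

Here $i_0$ and $C$ are fixed, and $i_p\to\infty$ slowly. For a given centre $x$, rings with different indices $i$ have gradients supported on disjoint edge sets. The rest of the argument is deterministic.

*Step 2: a map to the square.* Let $\theta_j$ be the unit current from $J_j$ to $I_j$. Put $\theta=(\theta_1,\theta_2)$, so that $\sum_e|\theta(e)|^2\le2\kappa(p)$. Let $U_j$ be the conjugate potential. It is defined on inner faces and boundary sides, and its difference across $e$ is $\theta_j(e)$. It is monotone along $J_j$ and $I_j$, and equals $0$ and $1$ on the two complementary arcs. Write $U=(U_1,U_2)\in[0,1]^2$.

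For almost every $t\in(0,1)$, the edges across which $U_j$ passes $t$ form a path $\gamma_j(t)$ from $J_j$ to $I_j$. Indeed, they carry a flow with one source and one sink, and $\theta_j$ has no directed cycle. An edge $e$ belongs to $\gamma_j(t)$ for a set of $t$ of measure $|\theta_j(e)|$. For almost every $z\in[1/4,3/4]^2$, planarity gives a common vertex $v=v_p(z)$ of $\gamma_1(z_1)$ and $\gamma_2(z_2)$.

We claim that $v$ is at distance at least $c\sqrt p$ from the boundary. Fix $N$ indices $i$ with $K_i^{1/2}r_i\le c_0\sqrt p/2$. Let $B$ be the ball around $v$ whose radius is the smallest of these $r_i$.

One of $I_j,J_j$ is at distance at least $c_0\sqrt p/2$ from $v$. The $N$ rings between $v$ and a point of that arc give functions $\phi_i$ equal to $1$ on $B$ and $0$ on the arc. For each of them,
$$\operatorname{Leb}\{t:\gamma_j(t)\text{ meets }B\}\le\sum_e|d\phi_i(e)|\,|\theta_j(e)|.$$
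By Cauchy–Schwarz and disjointness of the supports, the left side is at most $C/\sqrt N$. This is less than $1/4$ for large $N$.

Suppose $B$ contained a boundary corner. This corner lies outside $I_j\cup J_j$ for some $j$, so an adjacent side has $U_j\in\{0,1\}$. A vertex lies on $\gamma_j(t)$ for almost every $t$ between the extreme values of $U_j$ around it, and these intervals overlap for adjacent vertices. Thus $\gamma_j(t)$ would meet $B$ for almost every $t$ between $z_j$ and one of $0,1$. This contradiction proves the claim.

*Step 3: cycles through a face.* For each sufficiently large $i\le i_p$, take the ring $(\phi_i,f_i)$ between $v$ and $x_0$. For almost every $t\in(0,1)$, the edges along which $\phi_i$ passes $t$ separate the connected sets $X$ and $Y$. A minimal separating subset is dual to a simple cycle. This cycle passes through $f_i$, because $f_i$ is incident to both sets.

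By Step 2, the cycle uses only inner faces and separates $v$ from the whole boundary. Both $\gamma_1(z_1)$ and $\gamma_2(z_2)$ therefore cross it. Its image under $U$, with consecutive points joined by segments, is a closed polygon. This polygon passes through $U(f_i)$ and meets both the horizontal and the vertical line through $z$.

In particular its length is at least $|U(f_i)-z|$. Integrating over $t$ gives $|U(f_i)-z|\le\sum_e|d\phi_i(e)||\theta(e)|$. By disjointness of the supports,
$$\sum_i|U(f_i)-z|^2\le C.\tag{3.10}$$

For an edge $e$, let $S_e$ be the segment joining the values of $U$ on its two sides. Let $m_p$ be the measure which spreads mass $|\theta(e)|^2/\kappa(p)$ uniformly over each $S_e$. Its total mass is at most $2$. If $w\ge0$ is a Borel function whose line integral along each of these polygons is at least one, then
$$1\le\Big(\sum_e|d\phi_i(e)|\int_{S_e}w\Big)^2\le\mathcal E(\phi_i)\,\kappa(p)\int w^2\,dm_p\le C\int w^2\,dm_p.\tag{3.11}$$

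*Step 4: a Lebesgue point.* For each $i$ there are at most $K_i^{11}$ possible faces $f_i$. Pass to a subsequence along which the images of all these faces converge for every $i$, and $m_p$ converges weakly to a finite measure $m$. The limiting images form a countable set.

Choose $z$ as in Step 2, outside this set, such that for some finite $\varkappa$
$$|m-\varkappa\operatorname{Leb}|(\{\omega:|\omega-z|\le t\})=o(t^2)\quad\text{as }t\to0.\tag{3.12}$$
Almost every $z$ has these properties, by Lebesgue's differentiation theorem. Along a further subsequence, $U(f_i)\to\omega_i\ne z$ for each large $i$. By (3.10), $t_i:=|\omega_i-z|\to0$.

For $N>1$ put
$$w_i(\omega)=\frac{\mathbf 1\{t_i/(2N)\le|\omega-\omega_i|\le t_i/2\}}{|\omega-\omega_i|\log N}.$$
One of the two lines through $z$ is at distance at least $t_i/\sqrt2$ from $\omega_i$. For large $p$, every polygon from ring $i$ therefore crosses the annulus supporting $w_i$, and (3.11) applies. Since $w_i^2$ is bounded and upper semicontinuous, $\int w_i^2\,dm\ge1/C$.

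On the other hand, (3.12) gives $\int w_i^2\,dm\to2\pi\varkappa/\log N$ as $i\to\infty$. For large $N$ this is a contradiction. ∎

**Lemma 3.7.** *The pair $(R,\varrho)$ is regular, and $\varrho(s)\asymp\kappa(s)$ for large $s$.*

*Proof.* Under $\mathbf D_p$ with $a=a_0$, cover $J$ by boundedly many arcs of length $r^2$, where $r=c_0\sqrt p/2$. Apply Proposition 3.4 to them, with an arbitrary parameter $a$, and use Lemma 2.5(1) and (2.5). This shows that for each $a$ there is an integer $\Lambda_a$ such that
$$\kappa(p)\ge c\,\kappa_a(s)\quad\text{if }s\text{ is large and }\Lambda_as\le p\le\Lambda_*\Lambda_as,$$
with $c$ depending on $a$. Starting from a larger $p$, apply Proposition 3.6 repeatedly until this range is reached. With $\xi=\log2/\log\Lambda_*$, which does not depend on $a$, we get
$$\kappa_a(s)\le C_a(s/p)^\xi\kappa(p)\quad\text{for large }s\text{ and }p\ge\Lambda_as.\tag{3.13}$$
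In particular $\kappa(p)\ge cp^\xi$.

Next, in any map carrying the arcs (2.3),
$$R(x_0,x_s)\le16\max\{R(I,J),\,R(x_{-b},x_0),\,R(x_s,x_{s+b})\}.\tag{3.14}$$
To see this, let $\phi$ be the potential equal to $0$ at $x_0$ and $1$ at $x_s$. By the maximum principle and planarity, it is monotone along both boundary arcs joining these corners. If the last two resistances are at most $R(x_0,x_s)/16$, then $\phi\le1/4$ on $J$ and $\phi\ge3/4$ on $I$. This gives $R(I,J)\ge R(x_0,x_s)/4$.

By (3.14) and Lemma 2.6, with $\mathbf D_j$-probability at least $1/2$,
$$R(x_0,x_j)\le\max\{16\kappa_a(j),\,C_2\varrho(\lceil aj\rceil)\},$$
where $C_2$ does not depend on $a$. By Lemma 2.2, used with parameter $a_0$, and Rayleigh monotonicity, the same bound holds with $P_L$-probability at least $\delta_1$ whenever $L\ge j$. Only $j\le L$ matters in the definition of $\varrho$. Hence, for a constant $s_0=s_0(a)\ge1/a$,
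$$\varrho(s)\le\max\Big\{C_2\varrho(2as),\ 16\max_{s_0\le j\le s}\kappa_a(j),\ s_0\Big\}.$$

Fix $a$ with $C_2(2a)^\xi\le1$. For large $S$, induction on $s$ and (3.13) give
$$\varrho(s)\le C(s/S)^\xi\kappa(\Lambda_aS),\qquad1\le s\le S.$$
Finally, $R(I,J)\le R(x_0,x_s)$, so Lemma 2.6 gives $\kappa\le C\varrho$. Both assertions now follow from (2.7). ∎

*Proof of Theorem 3.1.* Regularity is Lemma 3.7, and (3.1) was proved in Section 3.2. Let $\eta$ be much smaller than $\varepsilon$.

For (3.2), cover $B(x,r)$ and the set $\{2r<d(x,\cdot)\le2r+1\}$ by balls of radius $r'=K^{-2\eta}r$ centred in the respective sets. By (3.1), $K^{C\eta}$ balls suffice. For each pair of balls, one from each cover, Proposition 3.5 gives a function $\phi_{ij}$ equal to $1$ on the first and $0$ on the second. By Lemma 3.7 and (2.7), its energy is at most $K^{C\eta}/\varrho(r^2)$. Take $\max_i\min_j\phi_{ij}$ and set it to zero outside $B(x,2r)$. This proves (3.2).

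For (3.3), apply Lemma 3.3 to $(R,\varrho)$. Every resistance ball of radius $T=K^\eta\varrho(r^2)$ has at least $cr^{2\alpha}$ vertices. By (3.2) and regularity, it is contained in the concentric graph ball of radius $K^{C\eta}r$. By (3.1), $B(x,r)$ therefore contains at most $K^{C\eta}$ points whose mutual resistances exceed $2T$. Since $B(x,r)$ is connected,
$$R(x,v)\le K^{C\eta}\varrho(r^2)\quad\text{for }v\in B(x,r).$$

It remains to localise this bound, which we do as in [4]. Write $B=B(x,K^\varepsilon r)$. By (3.2) and regularity, for small enough $\eta$ there is a function $\phi$ with values in $[0,1]$, equal to $1$ on $B(x,r)$ and $0$ outside $B(x,K^\varepsilon r/2)$, with $\mathcal E(\phi)\le1/(4R(x,v))$. If $f$ is the potential between $x$ and $v$ within $B$, then
$$\frac1{R(x,v)}\le\mathcal E(f\phi)\le\frac2{R_B(x,v)}+2\mathcal E(\phi).$$
Thus $R_B(x,v)\le4R(x,v)$, which proves (3.3). ∎

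## 4. Appendix

### 4.1. Random walk excursions

Let $\mathbf N$ be the intensity measure of the excursions from $Q$ at rate one. Write $X_0,X_1,\dots$ for the vertices of an excursion and $e_1,e_2,\dots$ for its oriented edges. The following proof uses the forward–backward martingale decomposition of Lyons and Zheng [25].

**Lemma 4.1.** *For any antisymmetric $\theta$, we have $\mathbf N\big[\max_k\big(\sum_{i\le k}\theta(e_i)\big)^2\big]\le C\mathcal E(\theta)$.*

*Proof.* The measure $\mathbf N$ is invariant under time reversal, and each oriented edge is traversed with $\mathbf N$-mean at most one. Let $\psi(v)$ be the average of $\theta$ over the edges leaving $v$ if $v\notin Q$, and put $\psi=0$ on $Q$. Define
$$D_i=\theta(e_i)-\psi(X_{i-1}),\qquad D_i'=-\theta(e_i)-\psi(X_i).$$
The partial sums of the $D_i$ form a martingale started at $D_1$, and $\mathbf N[\sum D_i^2]\le2\mathcal E(\theta)$. The same holds for the $D_i'$ read backwards. Moreover $\mathbf N[\sum\psi(X_i)^2]\le2\mathcal E(\theta)$. Now apply Doob's inequality to
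$$2\sum_{i\le k}\theta(e_i)=\sum_{i\le k}D_i-\sum_{i\le k}D_i'-\psi(X_k).\qquad∎$$

### 4.2. Results on labelled trees

We record two consequences of the facts in Section 2.2. First, the labels in $m$ independent mobiles are $O(\sqrt m)$ in probability. Hence, for one mobile with root label zero,
$$\mathbb P(\max|Z|\ge t)\le Ct^{-2}.\tag{4.1}$$
Second, visit the white vertices in depth-first order, revealing the labelled grandchildren of each in turn. A black child with at least $t^2$ children appears with probability of order $t^{-2\alpha}$. Thus, for $t\ge1$ and conditionally on the past,
$$\mathbb P(v\text{ has a grandchild with label at most }Z(v)-t)\ge ct^{-2\alpha}.\tag{4.2}$$

*Proof of Lemma 2.3.* Part (1) follows from (2.4), (4.1) and the diffusive scaling of the boundary bridge.

For (2), suppose first that $L/r^2$ is large. With high probability, on each side of the arc and within boundary distance $Cr^2$, there is a mobile root whose label is more than $2r+2$ below all labels on the arc. An edge passes only over corners whose labels are at least that of its upper end. The $2r$-neighbourhood of the arc is therefore contained in the mobiles between these two roots. If $L/r^2$ is bounded, use all the mobiles instead.

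In either case we are considering of order $r^2$ mobiles. Their contour label process, with time divided by $r^{2\alpha}$ and labels by $r$, is tight with continuous limits, and its duration is bounded below in probability. By (2.4), for small $v_0$, with high probability each of their vertices has $v_0r^{2\alpha}$ others within distance $r/4$. The vertex $y$, if relevant, is adjacent to one of these vertices.

For (3), choose at least $N/2$ corners of $\mathcal C$ at mutual boundary distance at least $r^2/2$, and consider the disjoint arcs of length $\eta r^2$ following them. Choose $\eta$ small, and then $c$ small. For each arc, with probability at least $1-\delta/2$, its labels and those of its mobiles are within $r/10$ of the initial label, and its mobiles contain at least $cr^{2\alpha}$ vertices. With probability $1-\delta$ this holds for at least half of the arcs. Apply (2.4) and take $N$ large.

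For (4), call a mobile *$t$-steep* if it contains a white vertex $u_1$ with the following two properties. First, $u_1$ and all earlier white vertices have labels within $t$ of the root label. Second, $u_1$ has a grandchild $u_2$ with $Z(u_2)\le Z(u_1)-20t$.

In an infinite forest, with probability at least $1/2$, the first $ct^{2\alpha}$ vertices lie in the first $t^2$ trees and have labels in $[-t,t]$. By (4.2), decomposing at the first suitable vertex, one of these trees is $t$-steep with probability at least $c$. Thus a single mobile is $t$-steep with probability at least $ct^{-2}$.

Put $s_j=\lfloor2^{-j}r^2\rfloor$ and $t_j=C_1\sqrt{js_j}$ for $j_0\le j\le j_1$. Choose $C_1$, $j_0$, $j_1$ and $r$ large, in that order. By Gaussian bounds for the bridge and a union bound, with probability $1-\delta/3$ the boundary labels oscillate by at most $t_j$ on every interval of length $2s_j$ starting in the $N$ given arcs, for all these $j$. Condition on such a bridge, and let $x\in\mathcal C$ have minimal label.

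At least $s_j/3$ mobiles are rooted at boundary distance between $s_j$ and $2s_j$ after $x$. One of them is $t_j$-steep with probability at least $c/j$, independently for different $j$. Since $\sum1/j=\infty$, this happens for some $j$ with probability $1-\delta/3$.

Find the farthest such mobile by examining the trees backwards. The mobiles between it and $x$ are still independent and unconditioned. By (4.1), their labels are within $t_j$ of their root labels with probability at least $1-C/j_0$. All labels from $x$ to $u_1$ are then within $2t_j$ of $Z(x)$. Hence
$$d(x,u_1)\le10t_j\le r,\qquad d(u_2,y)\le d(x,y)-18t_j.$$
The vertices $u_1,u_2$ lie on a common inner face. Since $t_j\ge t_{j_1}\ge\eta r$ for some $\eta>0$, this proves (4). ∎

*Proof of Lemma 2.4.* Work under $P^\bullet$. Fix $i\ge1$ and consider the event $-ir<\min Z\le-(i-1)r$. On this event no vertex has a grandchild with label at most $-ir$. By (4.2), each $v$ had conditional probability at least $c(Z(v)+ir+r)^{-2\alpha}$ of having one. On the same event, this quantity is at least $c(d(y,v)+r)^{-2\alpha}$.

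The first $r^{2\alpha}$ vertices contribute at most one to the sum in the lemma. The mobile has more vertices than this with probability at most $Cr^{-2}$. Apply the exponential supermartingale for the non-occurrence of these events from that time on. For $t\ge2$, the probability that our event occurs and the sum exceeds $t$ is at most $Cr^{-2}e^{-ct}$.

Sum over $i\le K^{A+2}$, and use (4.1) for larger $i$. Conditioning on $n\le|M|<2n$ multiplies the bound by at most $Cn^{1/\alpha}=CK^2r^2$. Take $t=C_A\log K$. ∎

*Proof of Lemma 2.5.* The density of $P_L^\bullet$ with respect to $P_L$ is of order $|M|/L^\alpha$. Under $P_L^\bullet$, $|M|-1$ is the sum of $L$ independent mobile sizes. Hence $|M|/L^\alpha$ exceeds $\lambda$ with probability at most $C\lambda^{-1/\alpha}$, and its negative moments are bounded. Cauchy–Schwarz gives the first bound in (1). Truncation at $\lambda=P_L(\mathcal A)^{-2/3}$ gives the second.

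Part (2) follows from (4.1).

For (3), the number of faces is a sum of independent geometric variables, one for each white vertex. Euler's formula gives the first bound. When we peel the edges at $o$ in turn, each step isolates $o$ with probability at least $c$. So $\deg o$ has an exponential tail under $P^\bullet$, and the second bound follows by re-rooting.

For (4), under $P$ the root face has degree $2\ell$ with probability $\asymp q_\ell W_\ell\asymp\ell^{-2\alpha-1}$. Thus $\mathbf D_s$ is at most $Cs^{2\alpha}$ times the restriction of $P$ to maps with $\ell\in[2s/3,5s/6]$. By the mobile coding and (1), outside an event of $\mathbf D_s$-probability $\delta$, we have $|M|\asymp s^\alpha$ and there are boundedly many faces with half-degree in this range. A uniform root lies on one of them with probability at most $Cs^{1-\alpha}$. Finally, $P(n\le|M|<2n)\asymp s^{-\alpha-1}$ for $n\asymp s^\alpha$. The product of the three factors is bounded. ∎
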